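\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\pd}{\partial}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Ancient solutions without noncollapsing]{Classification of ancient solutions to the Ricci flow without a noncollapsing assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
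We classify the 3-dimensional ancient solutions to the Ricci flow which do not have the product of the cigar soliton and a line as a limit. Neither noncollapsing nor symmetry is assumed. On $S^3$ these solutions are the shrinking sphere, Perelman's solution, and a one-parameter family of collapsed Type I solutions which we construct. This determines all Type I ancient solutions on $S^3$. In dimensions $n\ge4$ we remove the noncollapsing hypothesis from the classification of uniformly PIC ancient solutions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

By an \emph{ancient solution} we mean a connected, complete, nonflat solution $(M^n,g(t))$ of
\[
\pd_t g=-2\Ric ,\qquad -\infty<t<T,
\]
whose curvature is bounded on compact time intervals. It is of \emph{Type I} if $\limsup_{t\to-\infty}|t|\sup_M|\Rm|<\infty$, and of \emph{Type II} otherwise. It is \emph{noncollapsed} if, for some $\kappa>0$, every ball of radius $r$ on which $|\Rm|\le r^{-2}$ has volume at least $\kappa r^n$. Solutions are identified when they differ by a diffeomorphism, a parabolic rescaling and a translation in time.

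On $S^2$, Daskalopoulos, Hamilton and Sesum \cite{DHS} showed that the only ancient solutions are the round one and the King--Rosenau solution. Their theorem covers collapsed solutions. In dimension three the corresponding results assume noncollapsing. Daskalopoulos and Sesum \cite{DS} proved that a noncollapsed solution on $S^3$ with rotation and reflection symmetry is the round sphere or Perelman's Type II solution. Brendle, Daskalopoulos and Sesum \cite{BDS} obtained the same conclusion without symmetry. Brendle \cite{Br2} showed that the simply connected noncompact noncollapsed solutions are the round cylinder and the Bryant soliton.

Collapsed solutions are more plentiful. Examples are Fateev's solutions and the ancient Berger sphere \cite{Fa,BKN}, Lai's flying wings \cite{Lai}, and the solution of bounded girth in \cite{BBLL}. Cheng and Zhang \cite{CZ} showed that Type I solutions of positive sectional curvature are noncollapsed if $M$ is noncompact or even-dimensional, which leaves out $S^3$.

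The classical use of noncollapsing is to rule out the cigar soliton. We will assume only that the cigar does not occur.

\begin{definition}
A 3-dimensional ancient solution has a \emph{cigar limit} if there are times $t_i$, scales $\sigma_i>0$ and local diffeomorphisms $\Phi_i:B\to M$ such that $\sigma_i\Phi_i^*g(t_i+t/\sigma_i)$ converges in $C^\infty_{\rm loc}(B\times(-\infty,0])$ to the flow $\text{cigar}\times\R$. Here $B$ is a neighborhood of a point on the axis of $\text{cigar}\times\R$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm-main}
For a simply connected 3-dimensional ancient solution, the following are equivalent.
\begin{enumerate}
\item[(a)] It has no cigar limit.
\item[(b)] It satisfies $|\nabla R|\le CR^{3/2}$ for some constant $C$.
\item[(c)] It is the round sphere, the round cylinder, the Bryant soliton, Perelman's solution, or one of the solutions $g_\lambda$ of Theorem \ref{thm-I}.
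\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm-I}
There is a family $g_\lambda$, $0<\lambda\le1$, of pairwise distinct, collapsed, $T^2$-invariant Type I ancient solutions on $S^3$, such that every Type I ancient solution on $S^3$ is round or is one of the $g_\lambda$.
\end{theorem}

The solution $g_1$ is the ancient Berger sphere. For $\lambda<1$ we have not found $g_\lambda$ in the literature. As $t\to-\infty$ it collapses along the weighted Hopf field $\lambda\pd_{\phi_1}+\pd_{\phi_2}$, and its transverse geometry approaches a teardrop or football shrinking soliton. Conditions (a) and (b) are unchanged by passing to covers, so Theorem \ref{thm-main} describes the universal cover of any solution satisfying them. Solutions with a cigar limit, such as the Type II examples above, are not classified here.

In dimensions $n\ge4$ the exceptional family disappears. A solution is \emph{uniformly PIC} if, for some $\delta>0$,
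\[
R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}\ge\delta|\Rm|
\]
for all orthonormal four-frames. It is \emph{weakly PIC2} if $M\times\R^2$ has nonnegative isotropic curvature.

\begin{theorem}\label{thm-high}
Let $n\ge4$. A simply connected ancient solution which is uniformly PIC and weakly PIC2 is the round sphere, the round cylinder $S^{n-1}\times\R$, the Bryant soliton or Perelman's solution.
\end{theorem}

For noncollapsed solutions this is due to Brendle and Naff \cite{BN} and to Brendle, Daskalopoulos, Naff and Sesum \cite{BDNS}. The later improvements \cite{CL,BT,He} weaken the curvature assumptions but retain noncollapsing. The weakly PIC2 hypothesis is in fact redundant. Cho and Li \cite{CL} derive it from uniform PIC, without using noncollapsing, for $n=4$ and $n\ge12$, and the cones of Brendle and Tsiamis \cite{BT} extend their argument to all $n\ge5$. We use the noncollapsed classifications as inputs and do not reprove them. A criterion similar in spirit to Theorem \ref{thm-main} was proved for convex mean curvature flow by Bourni, Langford and Lynch \cite{BLL}.

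Section \ref{sec-outline} fixes notation and outlines the argument. Sections \ref{sec-II} and \ref{sec-I} treat Type II and Type I solutions. Section \ref{sec-asym} gives the asymptotics of the collapsed Type I solutions, and Section \ref{sec-proof} completes the proofs. The appendix collects a priori estimates.

\section{Outline of the proof}\label{sec-outline}

\subsection{Admissible solutions}
We call an ancient solution \emph{admissible} if either $n=3$ and it has no cigar limit, or $n\ge4$ and it is uniformly PIC and weakly PIC2. Admissibility passes to ancient solutions arising as limits of rescalings. Three-dimensional ancient solutions have nonnegative sectional curvature \cite{Ch}. Hence in all cases
\begin{equation}\label{eq-2pos}
\Ric(e_1,e_1)+\Ric(e_2,e_2)\ge cR>0\qquad\text{for orthonormal } e_1,e_2 .
\end{equation}
The matrix Harnack inequality holds \cite{Ha4,Br1}. In particular $\pd_tR\ge0$ and
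\begin{equation}\label{eq-harnack}
R(y,t_2)\ge R(x,t_1)\exp\Bigl(-\frac{d_{t_1}(x,y)^2}{2(t_2-t_1)}\Bigr),\qquad t_1<t_2 .
\end{equation}

We will also use two standard facts.
\begin{enumerate}
\item[(D)] If $\Ric\le K$ on the balls of radius $K^{-1/2}$ about $x$ and $y$, then $\frac d{dt}d_t(x,y)\ge-C\sqrt K$ \cite[8.3]{Pe}.
\item[(PT)] A closed simply connected $m$-manifold with finite $\pi_2$, $\Ric\ge\delta>0$ and $\sec\le1$ has $\inj\ge i(m,\delta)>0$ \cite{PT}. For $S^2$ the same conclusion is Klingenberg's estimate.
\end{enumerate}
We write $\avg$ for the mean value over $M$. For a scale $\tau$, the notation $T=\cO(\tau^{-p})$ means $|\nabla^jT|\le C_j\tau^{-p-j/2}$ for all $j\ge0$.

\subsection{The two types}
For a Type II solution we show that collapsing cannot occur at points of almost maximal curvature. This produces a steady soliton, then a neck, and a single neck forces its whole time slice to be noncollapsed.

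A collapsed Type I solution must have a small eigenvalue of the Hodge Laplacian on 1-forms. For $n\ge4$ the Bochner formula excludes this. For $n=3$ we turn the eigenform into an exact Killing field $X$. With $\cV(t)=\vol(M,g(t))$ and some constant $\Lambda$, we then have
\begin{equation}\label{eq-B}
\cV R\ge\Lambda^{-1},\qquad \cV|\Rm|\le\Lambda,\qquad \diam^2\le\Lambda\cV,\qquad|\nabla X|\le\Lambda R .
\end{equation}

\subsection{The conclusion}
Flows satisfying \eqref{eq-B} agree with explicit model metrics up to an error $\cO(\cV^{-1})$. This gives existence of $g_\lambda$. The error also has exactly the size which the Anderson--Chow estimate \cite{AC} can control, and this gives uniqueness. The construction of Killing fields from the vector heat equation and that estimate follows Brendle \cite{Br2}. Its use for comparing two flows follows Bamler and Kleiner \cite{BK}.

\section{Type II solutions}\label{sec-II}

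\begin{proposition}\label{prop-II}
Every admissible Type II solution is noncollapsed.
\end{proposition}

\subsection{Points of almost maximal curvature}
By a \emph{positive soliton} we mean a complete $(N^m,g,f)$ with $\sec\ge0$, $\nabla^2f=\Ric>0$, $\min f=f(o)=0$ and $R+|\nabla f|^2=1$. Its level sets $\Sigma_s=\{f=s\}$ are spheres with second fundamental form $\Ric/|\nabla f|$. Since $\nabla R=-2\Ric(\nabla f)$, the function $k(s)=\max_{\Sigma_s}R$ is decreasing, and $|\nabla f|\ge c$ on $\{f\ge1\}$. For $m\ge3$ the sphere $\Sigma_s$ is simply connected. Hence the Gauss equation and Gromov's theorem on almost flat manifolds \cite{Gr} give
\begin{equation}\label{eq-gromov}
k(s)\diam(\Sigma_s)^2\ge c\qquad(s\ge1).
\end{equation}
In particular, \emph{no positive soliton of dimension $m\ge3$ satisfies $\Ric\ge\delta Rg$ with $\delta>0$}. Otherwise $R$ would decay exponentially in $f$. The second fundamental forms would then be integrable in $s$, so $\diam\Sigma_s$ would be bounded, contradicting \eqref{eq-gromov}.

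\begin{lemma}\label{lem-max}
Let $g_i(t)$, $t\le1$, be parabolic rescalings of an admissible solution. Suppose that $R_i(p_i,0)\to1$ and $R_i(\cdot,1)\le1+o(1)$ on $B_{g_i(0)}(p_i,1)$. Then, along a subsequence and at time $0$, we have $\Ric_i(p_i)\ge c>0$ and $\inj(p_i)\ge c$, and $R_i$ has a critical point at distance $o(1)$ from $p_i$.
\end{lemma}

\begin{proof}
Pull the flows back to a small fixed ball $B\subset\R^n$ by the exponential map of $g_i(0)$ at $p_i$. By $\pd_tR\ge0$ and Shi's estimates, a subsequence converges to a flow on $B\times(-\infty,1)$. The limit satisfies the matrix Harnack inequality and $R\le1$, and $R(0,t)=1$ for $0\le t<1$.

By the strong maximum principle \cite{Ha2}, the rank of $\Ric$ is constant in space and nondecreasing in time. On a time interval of constant rank, the flow splits near $0$ into $\R^j$ and a factor with $\Ric>0$. By \eqref{eq-2pos}, $j\le1$. Choose $t_1\in(0,1)$ near which the rank is constant, and let $J$ be the largest interval ending at $t_1$ on which it has this value.

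On the factor with $\Ric>0$, define $V$ by $\nabla R=-2\Ric(V)$ and put $Z=\pd_tR-2\Ric(V,V)\ge0$. We use the pointwise computation underlying Hamilton's theorem on eternal solutions (see \cite{CH,Br1}). Together with the matrix Harnack inequality it gives
\[
(\pd_t-\Delta)Z\ge4R_{pq}(\nabla_lV_p-R_{lp})(\nabla_lV_q-R_{lq}).
\]
Since $Z(0,t_1)=0$, we get $Z\equiv0$ and $\nabla V=\Ric$ on $J$. Thus $\pd_tg=-L_Vg$. As $V$ is naturally determined by $g$, we also have $\pd_tV=-L_VV=0$. So $V$ vanishes at the origin for all $t\in J$, and the eigenvalues of $\Ric$ there do not depend on $t$. Hence the rank cannot drop, and $J=(-\infty,t_1]$. Moreover $R+|V|^2=1$.

This factor extends to a positive soliton. Write $V=\nabla f$ with $f(0,t)=0$, and let $D$ be a small sublevel set of $f(\cdot,0)$. The time-one map of $-V$ embeds $(D,g(-l))$ isometrically into $(D,g(-l-1))$, and we take the union over $l\in\mathbb N$. Since $V(f)=|V|^2$ increases along integral curves, $f(\cdot,-l)\to\infty$ on $\pd D$. As $|\nabla f|\le1$, the union is complete.

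Suppose $j=1$. If $n=3$, the factor is the cigar and we have found a cigar limit. If $n\ge4$, the factor has dimension at least three and $\Ric\ge cRg$ by \eqref{eq-2pos}. Both are impossible, so $j=0$.

At the origin we now have $\nabla R=0$ and $\nabla^2R=-2\Ric^2<0$. So for large $i$ the pulled back function $R_i(\cdot,0)$ has exactly one critical point $x_i$ in a fixed neighborhood of $0$, and $x_i\to0$. A sufficiently short geodesic loop at the image of $x_i$ would lift to a segment from $x_i$ to a second critical point in this neighborhood. Hence there are no such loops. This bounds the injectivity radius from below at the image of $x_i$, and therefore at $p_i$.
\end{proof}

To apply the lemma we use an elementary fact.
\begin{enumerate}
\item[(S)] Let $k>0$ be nondecreasing on a half-line $(-\infty,t_0]$, with $\limsup_{t\to-\infty}|t|k(t)=\infty$. Then there are $t_i$ such that $t_i'=t_i+2/k(t_i)\to-\infty$ and $k(t_i')/k(t_i)\to1$.
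\end{enumerate}
If not, there are $c>0$ and $t_*$ with $k(t')\ge(1+c)k(t)$ whenever $t'=t+2/k(t)\le t_*$. Iterating $t\mapsto t'$ until $t_*$ is passed gives $t_*-t\le C/k(t)$, a contradiction.

\subsection{Necks}
A point $y$ is the center of an \emph{$\epsilon$-neck} if, after scaling so that $R(y)=1$, the ball of radius $\epsilon^{-1}$ about $y$ is $\epsilon$-close in $C^{[1/\epsilon]}$ to a corresponding region in the round $S^{n-1}\times\R$.

\begin{lemma}\label{lem-soliton}
An admissible positive soliton contains $\epsilon$-necks for every $\epsilon>0$.
\end{lemma}

\begin{proof}
First we show that $k(s)\le C/s$. Otherwise (S), applied to $k(-t)$, gives $s_i$ with $s_i-2/k(s_i)\to\infty$ and $k(s_i-2/k(s_i))/k(s_i)\to1$. Rescale at a maximum point of $R$ on $\Sigma_{s_i}$. Since $|\nabla f|\le1$ and $k\le1$, Lemma \ref{lem-max} applies and produces critical points of $R$ different from $o$. This contradicts $\nabla R=-2\Ric(\nabla f)$.

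Next let $x,y\in\Sigma_s$ with $s$ large, and move them along $-\nabla f$ for time $s$. At time $t$ they lie in $\{f\ge s-t\}$, where $R\le C/(1+s-t)$. Since $|\nabla f|^2=1-R$, they end in $\{f\le C\log s\}$. By (D), $d(x,y)\le C\sqrt s$. Projecting a minimizing geodesic to $\Sigma_s$ along the gradient lines changes its length by a bounded factor. Thus $\diam\Sigma_s\le C\sqrt s$, and \eqref{eq-gromov} gives $k(s)\ge c/s$. Every point of $\Sigma_s$ comes from $\Sigma_{2s}$ after a time comparable to $s$, so \eqref{eq-harnack} gives
\[
c/s\le R\le C/s\qquad\text{on }\Sigma_s .
\]

For the unit normal $\nu$, Shi's estimates give $\Ric(\nu,\nu)\le C|\nabla R|\le Cs^{-3/2}$. If $e$ is a unit tangent vector, the Gauss equation and \eqref{eq-2pos} then yield
\[
\Ric_{\Sigma_s}(e,e)\ge\Ric(e,e)-\Ric(\nu,\nu)\ge c/s .
\]
By (PT), $\inj\Sigma_s\ge c\sqrt s$. By the coarea formula, balls of radius $C\sqrt s$ centered on $\Sigma_s$ have volume at least $cs^{n/2}$. So the flows rescaled by $s^{-1}$ at points of $\Sigma_s$ subconverge as $s\to\infty$. The functions $(f-s)/\sqrt s$ converge to a function with parallel unit gradient, whose level sets are diffeomorphic to $S^{n-1}$. By Lemma \ref{lem-product}, the limit is the round cylinder.
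\end{proof}

\begin{lemma}\label{lem-neck}
For each admissible solution there are $\delta,\kappa>0$ such that every time slice containing a $\delta$-neck is $\kappa$-noncollapsed.
\end{lemma}

\begin{proof}
Write $\rho=R^{-1/2}$ and fix a small $\epsilon$. Choose $\epsilon'$ so that every point within distance $\rho(y)$ of the center $y$ of an $\epsilon'$-neck is the center of an $\epsilon$-neck.

We claim that there is $A\ge1$ with the following property. \emph{If $y$ is the center of an $\epsilon$-neck and the midpoint of a minimizing geodesic of length $2A\rho(y)$, then $y$ is the center of an $\epsilon'$-neck.}

Otherwise take counterexamples with $A\to\infty$ and rescale so that $\rho(y)=1$. By Lemma \ref{lem-volume} they subconverge. The final slice of the limit contains a line, so it is a product $N\times\R$, and it also contains a $2\epsilon$-neck. The direction of $\R$ lies in the kernel of $\Ric$ and is therefore almost parallel to the axis of the neck. So the central sphere of the neck projects to $N$ by a local diffeomorphism. The projection is injective, because the axial coordinate is strictly monotone along segments in the $\R$ direction inside the neck. Hence $N\cong S^{n-1}$. By Lemma \ref{lem-product} the limit is the round cylinder, which proves the claim.

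Let $y_0$ be the center of a $\delta$-neck, with $\rho(y_0)=1$, and let $x$ be any point. Fix a minimizing geodesic from $y_0$ to $x$. Suppose that a point $y$ on it is the center of an $\epsilon$-neck and $d(y,x)>A\rho(y)$. We show that, for small $\delta$, it is the center of an $\epsilon'$-neck. This is clear if $s:=d(y_0,y)\le(2\delta)^{-1}$. If $s>(2\delta)^{-1}$, Bishop--Gromov gives
\[
c\rho(y)^n\le\vol B(y_0,s+\rho(y))\le C\delta^{n-1}(s+\rho(y))^n .
\]
For small $\delta$ this forces $s\ge A\rho(y)$, and the claim applies.

We can therefore advance along the geodesic in steps of length $\rho$ until we reach the center $y$ of an $\epsilon$-neck with $d(x,y)\le A\rho(y)$. If $|\Rm|\le r^{-2}$ on $B(x,r)$, then $r\le CA\rho(y)$. Since $\vol B(y,\rho(y))\ge c\rho(y)^n$, Bishop--Gromov gives $\vol B(x,r)\ge\kappa r^n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-II}]
Apply (S) to $k(t)=\sup_MR(\cdot,t)$, and rescale at time $t_i$ around a point where $R\ge(1-1/i)k(t_i)$. By Lemma \ref{lem-max} the flows subconverge to a complete flow, whose Ricci curvature is positive at the base point. The argument with $Z$ now applies on the whole limit and gives a vector field $V$ with $\nabla V=\Ric>0$ that vanishes at the base point. On the universal cover, $V$ is the gradient of a strictly convex function and so has only one zero. Hence the limit is simply connected and is a positive soliton.

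By Lemma \ref{lem-soliton}, the slices $(M,g(t_i))$ contain $\delta$-necks for large $i$. Lemmas \ref{lem-neck} and \ref{lem-criterion} finish the proof.
\end{proof}

\section{Type I solutions}\label{sec-I}

\begin{proposition}\label{prop-I}
Let $(M,g(t))$ be a simply connected admissible Type I solution which is not noncollapsed. Then $M=S^3$. Moreover there is a time-independent Killing field $X$ such that $|X|\to1$ uniformly as $t\to-\infty$. For $t\ll-1$, the volume $\cV(t)$ is comparable to $|t|$ and \eqref{eq-B} holds.
\end{proposition}

\subsection{Reduction to dimension three}
Suppose first that $M$ is noncompact (compare \cite{CZ}). By \cite[Theorem 5.1]{CW}, each time slice is the isometric product of its soul and a manifold diffeomorphic to Euclidean space. Since $n=3$ or the isotropic curvature is positive, either the second factor is $\R$ or the soul is a point. In the first case Lemma \ref{lem-product} gives the round cylinder. In the second case $\inj\ge\pi/\sqrt{\sup\sec}\ge c\sqrt{|t|}$ by Sharafutdinov's estimate \cite{Sh}, and Lemma \ref{lem-criterion} shows that the solution is noncollapsed.

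So $M$ is compact. Let $0$ be the singular time, so that $\max R\ge c/|t|$. From (D), \eqref{eq-harnack} and Shi's estimates we obtain, for every compact Type I solution with the curvature conditions above,
\begin{equation}\label{eq-typeI}
R\ge c/|t|,\qquad\Rm=\cO(|t|^{-1}),\qquad\diam\le C\sqrt{|t|}\qquad(t\le-1).
\end{equation}

Let $\lambda_1$ be the smallest eigenvalue of $\Ric$. We claim that $|t|\lambda_1\to0$ uniformly as $t\to-\infty$. If not, the gradient bound and Bishop--Gromov give $\avg\lambda_1(\cdot,t_i)\ge c/|t_i|$ for some $t_i\to-\infty$. Since $\sec\ge0$, the function $\lambda_1$ is a supersolution of the heat equation. By \eqref{eq-mean}, $\Ric\ge c/|t_i|$ at time $t_i/2$. We have $\pi_2(M)=0$, by Poincar\'e duality for $n=3$ and by \cite{MM} for $n\ge4$. So (PT) and Lemma \ref{lem-criterion} imply that the solution is noncollapsed, a contradiction.

By \eqref{eq-2pos} the eigenvalue $\lambda_1$ is simple for $t\ll-1$, and it has a global unit eigenvector field $E$. In every local limit of rescalings by $|t|^{-1}$, the kernel of $\Ric$ is parallel by the strong maximum principle. Hence $|\nabla E|^2+\Ric(E,E)=o(|t|^{-1})$, and the Hodge Laplacian on 1-forms has an eigenvalue $o(|t|^{-1})$. There are no harmonic 1-forms. On exact forms the eigenvalues are at least $c/|t|$, by the Li--Yau bound $c\diam^{-2}$ for functions. So the small eigenvalue has a coexact eigenform $\alpha$, and $d\alpha\neq0$ is an eigenform with the same eigenvalue.

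Suppose $n\ge4$, and write a 2-form at a point as $\sum_p z_p\,e_{2p-1}\wedge e_{2p}$. Let $A_{pq}$ be the sum of the four sectional curvatures between $\{e_{2p-1},e_{2p}\}$ and $\{e_{2q-1},e_{2q}\}$. The curvature term in the Bochner formula is at least
\[
\sum_{p<q}\Bigl((z_p^2+z_q^2)A_{pq}-4z_pz_qR_{2p-1,2p,2q-1,2q}\Bigr)\ge cR\sum_pz_p^2 .
\]
Here we used uniform PIC and, for odd $n$, discarded nonnegative sectional curvatures. So all eigenvalues on 2-forms are at least $c/|t|$, a contradiction. Hence $n=3$ and $M=S^3$.

\subsection{A contraction estimate}
Let $\Delta_L$ denote the Lichnerowicz Laplacian.

\begin{lemma}\label{lem-contract}
For a Type I solution on $S^3$ there are $c_0,C>0$ with the following property. Let $t\le-1$ and $m>0$. Suppose that $\pd_th=\Delta_Lh+Q$ on $M\times[8t,t]$, with $|h|\le mR$ and $|Q|\le qR^2$. If $|\tr h|\le c_0mR$ at some point at time $4t$, then $|h|\le((1-c_0)m+Cq)R$ at time $t$.
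\end{lemma}

\begin{proof}
We may assume $q\le m$. Let $\epsilon$ be a small absolute constant. If $c_0\le\epsilon/2$, interior H\"older estimates give $|\tr h|\le\epsilon mR$ on a parabolic neighborhood $P$ of the given point, of size $c\sqrt{|t|}$.

Write $\Rm(h,h)=R_{ikjl}h_{ij}h_{kl}$. If $h$ is trace-free, at most one product $h_ih_j$ of two of its eigenvalues is positive, and it is at most $|h|^2/6$. Since $0\le\sec\le R/2$, we get $\Rm(h,h)\le R|h|^2/6$. For general $h$ it follows that
\[
\Rm(h,h)\le\tfrac16R|h|^2+CR|h||\tr h| .
\]
Put $u=mR-|h|\ge0$. Using $|\Ric|^2\ge R^2/3$ on $P$, and Lemma \ref{lem-AC} elsewhere, we obtain in the barrier sense
\[
(\pd_t-\Delta)u\ge\tfrac14mR^2\,1_P-qR^2 .
\]
The time slices of $P$ occupy a definite fraction of the volume, by Bishop--Gromov. Duhamel's formula and \eqref{eq-mean} now give $u\ge(cm-Cq)/|t|$ at time $t$. Decreasing $c_0$ completes the proof.
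\end{proof}

\subsection{The Killing field}
\begin{proof}[End of the proof of Proposition \ref{prop-I}]
Let $\mu(t)$ be the least absolute value of an eigenvalue of $*d$ on coexact 1-forms. We have shown that $\eta:=\mu\sqrt{|t|}\to0$. We first prove
\begin{equation}\label{eq-mu}
\mu(t)\le C/|t| .
\end{equation}
Expanding in eigenforms shows that
\[
\mu=\min_\alpha\ \frac{\int|d\alpha|^2\,dV}{\bigl|\int\alpha\wedge d\alpha\bigr|},
\]
and the denominator does not depend on the metric. Let $\alpha$ be a minimizing eigenform with $\avg|\alpha|^2=1$. Differentiating the numerator gives, for almost every $t$,
\[
(\log\mu)'=\avg\bigl(R|\alpha|^2-2\Ric(\alpha,\alpha)\bigr).
\]
The Bochner formula gives $\avg(|\nabla\alpha|^2+\Ric(\alpha,\alpha))=\mu^2$, and the Poincar\'e inequality gives $\avg\bigl||\alpha|^2-1\bigr|\le C\eta$. Since $(\log\cV)'=-\avg R$, we conclude that
\begin{equation}\label{eq-muV}
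|(\log\mu\cV)'|\le C\eta/|t| .
\end{equation}
Let $I=\int R\,dV=-\cV'$. In terms of the principal sectional curvatures $K_i$,
\begin{equation}\label{eq-I}
I'=\int(2|\Ric|^2-R^2)=-4\int(K_1K_2+K_1K_3+K_2K_3)\le0 .
\end{equation}
Thus $\cV\ge c|t|$ for $t\le-1$. As $\eta\to0$, \eqref{eq-muV} gives $\mu\cV\le C|t|^{1/4}$, and hence $\eta\le C|t|^{-1/4}$. The right side of \eqref{eq-muV} is therefore integrable, and \eqref{eq-mu} follows.

For $s\ll-1$, solve $\pd_tX=\Delta X+\Ric(X)$ with $X(s)$ dual to the eigenform $\alpha$ at time $s$. Then
\begin{equation}\label{eq-X}
(\pd_t-\Delta)|X|^2=-2|\nabla X|^2 .
\end{equation}
Furthermore $h=L_Xg$ solves $\pd_th=\Delta_Lh$, and $dX^\flat$ solves the Hodge heat equation; see \cite{Br2}. At time $s$ both have quadratic mean at most $C/|s|$, by \eqref{eq-mu}. By Lemma \ref{lem-AC}, the same bound holds on $[s,s/2]$, and \eqref{eq-mean} gives $|\nabla X|\le C/|s|$ at time $s/2$. Integrating \eqref{eq-X} shows that $\avg|X|^2$ is bounded above and below at that time, so $c\le|X|\le C$ there.

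By Lemma \ref{lem-AC} again, $|\nabla X|\le CR$ for $t\ge s/2$. Then \eqref{eq-X} gives $c/2\le|X|\le C$ for $s/2\le t\le t_1$, where $t_1$ is independent of $s$.

Since $\int\tr h=2\int\operatorname{div}X=0$, Lemma \ref{lem-contract} applies on every interval $[8t,t]$ after time $s/2$. It gives $|h|\le C(t/s)^{c}R$. Letting $s\to-\infty$, we obtain a solution $X$ on $(-\infty,t_1]$ with
\[
L_Xg=0,\qquad c\le|X|\le C,\qquad|\nabla X|\le CR .
\]
A Killing field satisfies $\Delta X+\Ric(X)=0$, so $X$ is independent of $t$. Since $\max|X|$ is monotone and $\osc|X|\le C|t|^{-1/2}$, we can normalize so that $|X|\to1$ as $t\to-\infty$.

Finally, \eqref{eq-I} and $\int\Ric(X,X)=\int|\nabla X|^2$ give
\[
|I'|\le C\int R\lambda_1\le\frac C{|t|}\int|\nabla X|^2\le\frac{CI}{t^2}.
\]
Hence $I$ is bounded and $\cV\le C|t|$. Now \eqref{eq-B} follows from \eqref{eq-typeI}.
\end{proof}

\section{Asymptotics of collapsed Type I solutions}\label{sec-asym}

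\subsection{Transverse geometry and the models}
Let $X$ be a nowhere vanishing Killing field on $(S^3,g)$. Write
\[
g=\bar g+\varphi^2\theta^2,\qquad\varphi=|X|,\qquad\theta=X^\flat/\varphi^2 .
\]
A covariant tensor is \emph{transverse} if it is $X$-invariant and annihilates $X$. Locally it is a tensor on the quotient surface, which carries the metric $\bar g$. We write $\bar R,\bar\nabla,\bar\Delta,d\bar A$ for the objects associated with $\bar g$, and we put $d\theta=F\,d\bar A$. The orbits of $X$ need not be closed, so all integrals are taken on $S^3$ with respect to $dm=\theta\wedge d\bar A$. This is the volume form of $\bar g+\theta^2$, whose Laplacian agrees with $\bar\Delta$ on invariant functions.

Transverse 3-forms vanish. Hence $dm$ and $\int\theta\wedge d\theta$ are unchanged when a transverse 1-form is added to $\theta$. Also $\int\bar R\,dm$ is unchanged by deformations of $\bar g$, since its first variation is the integral of a divergence.

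Let $r$ be the mean value of $\bar R$. Following Hamilton \cite{Ha3}, define
\[
\bar\Delta f=r-\bar R,\qquad S=\bar\nabla^2f+\tfrac12(\bar R-r)\bar g .
\]

We now define the models. Use coordinates $x=|z_1|^2\in[0,1]$ and $\phi_j=\arg z_j$ on $S^3\subset\mathbb C^2$. Given $a,b>0$, set $\chi=2/a+2/b$. The function $1/\beta-1/(e^\beta-1)$ decreases strictly from $1$ to $0$ on $\R$, so there is a unique $\beta$ with
\begin{equation}\label{eq-beta}
\frac1\beta-\frac1{e^\beta-1}=\frac a{a+b}.
\end{equation}
Put
\[
p(x)=\frac{e^{\beta x}-1}{e^\beta-1},\qquad\psi(x)=\frac\chi\beta\,(x-p(x)),
\]
where we take limits if $\beta=0$. Then
\begin{equation}\label{eq-ODE}
\psi''-\beta\psi'+\chi=0,\quad\psi(0)=\psi(1)=0,\quad\psi'(0)=2/b,\quad\psi'(1)=-2/a .
\end{equation}
For $L>0$, define $X_{a,b}=a\pd_{\phi_1}+b\pd_{\phi_2}$ and
\[
m_{a,b}(L)=L\Bigl(\frac{dx^2}\psi+\psi\,(b\,d\phi_1-a\,d\phi_2)^2\Bigr)+\Bigl(\frac pa\,d\phi_1+\frac{1-p}b\,d\phi_2\Bigr)^2 .
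\]
By \eqref{eq-ODE} this is a smooth metric on $S^3$, with unit Killing field $X_{a,b}$. It satisfies
\[
S=0,\qquad\bar R=-\psi''/L=\chi p'/L>0,\qquad F=\frac{\bar R}{2(a+b)},
\]
and
\begin{equation}\label{eq-inv}
\int dm=4\pi^2L,\qquad\int\bar R\,dm=4\pi^2\chi,\qquad\Bigl|\int\theta\wedge d\theta\Bigr|=\frac{4\pi^2}{ab}.
\end{equation}
The last two integrals determine the unordered pair $\{a,b\}$.

\begin{lemma}\label{lem-model}
Suppose that $\varphi=1$, $S=0$, $\bar R>0$ and $F=y_0\bar R$ for a constant $y_0$. Then $(g,X)$ is diffeomorphic to some $(m_{a,b}(L),X_{a,b})$.
\end{lemma}

\begin{proof}
We have $y_0\ne0$, since otherwise $\theta$ is exact, contradicting $\theta(X)=1$. We first find a 2-torus of isometries containing the flow of $X$.

Suppose $f$ is not constant, and let $J$ be the transverse rotation by $\pi/2$. The equation $S=0$ implies that $J\bar\nabla f$ preserves $\bar g$ and that $d\bar R=\bar R\,df$. Hence, for one choice of sign, the horizontal lift of $J\bar\nabla f$ plus $\pm y_0\bar RX$ preserves $\theta$ as well. This is a Killing field which commutes with $X$ and is independent of it. If $f$ is constant, then $\bar R$ and $F$ are constant, and $\bar g+c^2\theta^2$ is round when $c^2F^2=\bar R/2$. So $X$ lies in a maximal torus of $SO(4)$, which preserves $\bar g$ and $\theta$.

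Every effective $T^2$-action on $S^3$ is equivalent to the standard one. So we may take $X=X_{a,b}$ with $a,b>0$. Use a geodesic orthogonal to the orbits as a section, and let $x\in[0,1]$ be proportional to the enclosed $dm$-volume. Then $\bar g$ has the form of the first term of $m_{a,b}(L)$ for some function $\psi$, and smoothness gives the boundary conditions in \eqref{eq-ODE}. The equation $S=0$ says that $f=\beta x+\text{const}$ for some $\beta$. Then $\bar\Delta f=r-\bar R$ is the ODE in \eqref{eq-ODE}, and the boundary conditions force \eqref{eq-beta}.

Finally, $\theta=(P/a)\,d\phi_1+((1-P)/b)\,d\phi_2$ for a function $P(x)$ with $P(0)=0$ and $P(1)=1$. The condition $F=y_0\bar R$ makes $P'$ proportional to $\psi''$. Thus $P=p$.
\end{proof}

\subsection{Approximation by the models}

\begin{proposition}\label{prop-asym}
Let $g(t)$ be a Ricci flow on $S^3$ with a time-independent Killing field $X$, satisfying \eqref{eq-B}. Assume one of the following.
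\begin{enumerate}
\item[(i)] The flow is ancient and $|X|\to1$ uniformly as $t\to-\infty$.
\item[(ii)] At the initial time, $(g,X)=(m_{a,b}(L_0),X_{a,b})$.
\end{enumerate}
Then there is a constant $\cV_0$, and in case \textup{(i)} a pair $a,b>0$, such that the following holds whenever $\cV(t)\ge\cV_0$. We have $|X|=1+\cO(\cV^{-1})$, and there is a diffeomorphism $\Psi_t$ carrying $X_{a,b}$ to $X$ with
\begin{equation}\label{eq-asym}
\Psi_t^*g(t)=m_{a,b}(L(t))+\cO(\cV^{-1}).
\end{equation}
Here $L=(4\pi^2)^{-1}\int dm$, and for a constant $\gamma=\gamma(a,b)$,
\begin{equation}\label{eq-L}
L'=-\chi+\gamma/L+O(L^{-2}).
\end{equation}
In case \textup{(ii)}, $\cV_0$ and all constants depend only on $\Lambda,a,b$.
\end{proposition}

\begin{proof}
By \eqref{eq-B} we have $-C\le\cV'\le-c$. So the estimates of Section \ref{sec-linear} apply with $\tau=\cV$, and $\int^t\cV^{-2}\,dt\le C/\cV(t)$. In case (ii), the derivative estimates below hold up to the initial time because the initial data satisfy them.

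\emph{Step 1: the reduced equations.}
Interior estimates give $\Rm=\cO(\cV^{-1})$ and $\nabla X=\cO(\cV^{-1})$. By \eqref{eq-X} and the maximum principle, $\varphi=1+\cO(\cV^{-1})$. Hence also $F=\cO(\cV^{-1})$. O'Neill's formulas give (compare \cite{LS})
\begin{equation}\label{eq-red}
\pd_t\bar g=(\varphi^2F^2-\bar R)\bar g+2\varphi^{-1}\bar\nabla^2\varphi,\qquad\pd_t\theta=-\varphi^{-3}\bar\delta(\varphi^3d\theta),
\end{equation}
where $\bar\delta$ is the transverse codifferential. They also give $R=\bar R+\cO(\cV^{-2})$. In particular $\bar R\ge c/\cV$ when $\cV$ is large, and
\begin{equation}\label{eq-2d}
\pd_t\bar g=-\bar R\bar g+\cO(\cV^{-2}).
\end{equation}

\emph{Step 2: the curvature of the connection.}
From \eqref{eq-red},
\[
(\pd_t-\bar\Delta)\bar R=\bar R^2+\cO(\cV^{-3}),\qquad(\pd_t-\bar\Delta)F=\bar RF+\cO(\cV^{-3}).
\]
The bounded function $y=F/\bar R$ therefore solves
\[
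(\pd_t-\bar\Delta)y=2\langle\bar\nabla\log\bar R,\bar\nabla y\rangle+\cO(\cV^{-2}).
\]
If $\cV(t')=2\cV(t)$, then \eqref{eq-osc} gives $\osc y(t)\le(1-c)\osc y(t')+C/\cV(t)$. Iterate this backward, using in case (ii) that $y$ is initially constant. We obtain $\osc y\le C/\cV$. By interior estimates, at each time $y$ is a constant plus $\cO(\cV^{-1})$.

\emph{Step 3: the soliton tensor.}
Under the exact flow $\pd_t\bar g=-\bar R\bar g$, Hamilton's computation \cite{Ha3} gives $r'=r^2$ and
\begin{equation}\label{eq-S}
\pd_tS=\bar\Delta S+(r-2\bar R)S .
\end{equation}
By \eqref{eq-poisson}, the error in \eqref{eq-2d} contributes $\cO(\cV^{-2})$ to $\pd_tf$, up to a constant. Hence it contributes $\cO(\cV^{-3})$ to $\pd_tS$ and to $r'$. So the bounded function $N=|S|/r$ satisfies, in the barrier sense,
\[
(\pd_t-\bar\Delta)N\le-\bar RN+C\cV^{-2}.
\]
In case (i) we have $\int_{-\infty}\min\bar R\,dt=\infty$, and in case (ii) $N$ vanishes initially. The maximum principle gives $N\le C/\cV$. Interior estimates then give $S=\cO(\cV^{-2})$.

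\emph{Step 4: a nearby exact soliton.}
We use the convergence argument of Hamilton and Wu \cite{Ha3,Wu}. Fix $t$, scale $\bar g$ so that $r=1$, and put $\epsilon=1/\cV(t)$. Then $c\le\bar R\le C$ and $|\bar\nabla^jS|\le C_j\epsilon$.

Run the flow $\pd_s\bar g_s=(1-\bar R_s)\bar g_s$ starting from $\bar g$. For $\bar g_s=e^v\bar g$, this is the equation
\[
\pd_sv=1-e^{-v}(\bar R-\bar\Delta v).
\]
Replacing $\bar\Delta$ by the Laplacian of $\bar g+\theta^2$ makes it a parabolic equation on $S^3$, whose solution is $X$-invariant. The solution exists as long as $\bar R_s$ is bounded, and Shi's estimates hold for $\bar g_s$.

Along this flow $S$ satisfies \eqref{eq-S} with $r=1$, and so $(\pd_s-\bar\Delta)|S|^2\le-2\bar R_s|S|^2$. As long as $c/2\le\bar R_s\le2C$, the maximum principle and Bernstein estimates give $|\bar\nabla^jS|\le C_j\epsilon e^{-cs/2}$. Pull back by the flow of the horizontal lift of $-\bar\nabla f_s$, which commutes with $X$. The resulting metrics have $s$-derivative $-2S$, so they stay within $C_j\epsilon$ of $\bar g$ in $C^j$. For small $\epsilon$ the curvature bounds therefore persist for all $s$, and the metrics converge.

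Undoing the scaling, we obtain a transverse metric $\bar g_\infty=\bar g+\cO(\cV^{-1})$ with $S=0$, positive curvature and the same value of $L$.

\emph{Step 5: conclusion.}
Choose the constant $y_0$ so that $\theta\wedge(d\theta-y_0\bar R_\infty d\bar A_\infty)$ has integral zero. By Step 2, the 2-form in parentheses is $\cO(\cV^{-2})$. By \eqref{eq-poisson} it equals $d\bar*_\infty dw$ for an invariant function $w=\cO(\cV^{-1})$. Put $\theta_\infty=\theta-\bar*_\infty dw$. Then
\[
g=\bar g_\infty+\theta_\infty^2+\cO(\cV^{-1}),
\]
and Lemma \ref{lem-model} gives \eqref{eq-asym}. The last two integrals in \eqref{eq-inv} were constant under all our deformations and are constant in $t$. So $\{a,b\}$ does not depend on $t$.

Finally, by \eqref{eq-red},
\[
4\pi^2L'=\int\bigl(-\bar R+\varphi^2F^2+|\bar\nabla\log\varphi|^2\bigr)\,dm .
\]
The last term contributes $O(L^{-2})$. The middle term agrees up to $O(L^{-2})$ with its value on $m_{a,b}(L)$, which has the form $4\pi^2\gamma/L$. This proves \eqref{eq-L}.
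\end{proof}

\section{Proofs of the theorems}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{thm-I}]
A Type I solution on $S^3$ satisfies $|\nabla R|\le CR^{3/2}$, by \eqref{eq-typeI} and by Hamilton's convergence theorem \cite{Ha1} near the singular time. On $\text{cigar}\times\R$, the ratio $|\nabla R|/R^{3/2}$ tends to infinity as $t\to-\infty$ at every point off the axis. So the solution is admissible.

If it is noncollapsed, it is round by \cite{BDS}. Otherwise Propositions \ref{prop-I} and \ref{prop-asym} associate to it a pair $\{a,b\}$. Parabolic rescaling multiplies $a$ and $b$ by the same arbitrary factor, so we may take $(a,b)=(\lambda,1)$ with $0<\lambda\le1$. By \eqref{eq-asym}, $\max R/\min R\to e^{\beta}$ as $t\to-\infty$, and $\beta$ determines $\lambda$ by \eqref{eq-beta}. It remains to show that each pair belongs to exactly one solution.

\smallskip
\emph{Uniqueness.}
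Let $g(t)$ and $\hat g(t)$ have the same pair. By \eqref{eq-L}, both $L$ and $\hat L$ equal $\chi|t|+O(\log|t|)$. Hence $L'-\hat L'=O(t^{-2}\log|t|)$, and $L-\hat L$ is bounded. Fix $s\in\R$. By \eqref{eq-asym}, for every $t\ll-1$ the metric $\hat g(t+s)$ is isometric to $g(t)+\cO(|t|^{-1})$. In particular
\[
D_s(t)=\vol\hat g(t+s)-\vol g(t)
\]
is bounded as $t\to-\infty$.

Choose $t_i\to-\infty$ and solve the Ricci--DeTurck flow $g+h_i$, with background $g(t)$, starting from this copy of $\hat g(t_i+s)$. The equation is $\pd_th=\Delta_Lh+Q$, where for small $h$
\[
|Q|\le C\bigl(|h||\nabla^2h|+|\nabla h|^2+|\Rm||h|^2\bigr).
\]
Initially $|h_i|\le KR$, with $K$ independent of $i$. As long as $|h_i|\le2KR$ and $|t|$ is large, interior estimates give $h_i=\cO(|t|^{-1})$ and $|Q|\le C|t|^{-3}$. By Lemma \ref{lem-AC}, $\max|h_i|/R$ then increases by at most $C/|t|$ up to time $t$. So the bound persists up to a time $t_1$ independent of $i$. Passing to a limit, we get a solution $h$ on $(-\infty,t_1]$ with $|h|\le2KR$, such that $g(t)+h(t)$ is isometric to $\hat g(t+s)$ for each $t$.

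Let $m(t)=\max|h|/R$ and $m^*(t)=\sup_{t'\le t}m(t')$. Interior estimates give $|Q|\le Cm^*(t)^2|t|^{-3}$. Therefore
\begin{equation}\label{eq-m}
m(t)\le m(t')+Cm^*(t)^2/|t|\qquad(t'\le t).
\end{equation}
It follows that $m(t)$ has a limit $m_\infty$ as $t\to-\infty$.

If $m_\infty=0$, then \eqref{eq-m} gives $m^*\le C(m^*)^2/|t|$, so $h=0$ for $t\ll-1$. By forward and backward uniqueness \cite{Ko}, the flows $g(t)$ and $\hat g(t+s)$ are then isometric.

If $m_\infty>0$, Lemma \ref{lem-contract} shows that $|\tr h|\ge c_0m_\infty R$ everywhere for $t\ll-1$. So $\tr h$ has a fixed sign. We have
\[
D_s(t)=\tfrac12\int\tr h\,dV+O(|t|^{-1}),\qquad\int R\,dV\ge c .
\]
Hence $s$ belongs to one of the sets
\[
U_+=\{s:\liminf_{t\to-\infty}D_s(t)>0\},\qquad U_-=\{s:\limsup_{t\to-\infty}D_s(t)<0\}.
\]
On the other hand, $-C\le\pd_sD_s(t)\le-c$ whenever $t+s\le-1$, and $D_0$ is bounded. So $U_+$ and $U_-$ are open, disjoint and nonempty, and they cannot cover $\R$. For a value of $s$ in neither set we have $m_\infty=0$. This proves uniqueness.

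\smallskip
\emph{Existence.}
Fix $a,b$. Choose $\Lambda$ so that all models $m_{a,b}(L)$ with $L$ large satisfy \eqref{eq-B} with $\Lambda/2$ in place of $\Lambda$. Run the Ricci flow from $m_{a,b}(L_i)$, where $L_i\to\infty$.

As long as \eqref{eq-B} holds and $\cV\ge\cV_0$, Proposition \ref{prop-asym} applies. After increasing $\cV_0$, \eqref{eq-asym} shows that the first three inequalities in \eqref{eq-B} are strict. The fourth is strict as well, because $\max|dX^\flat|/R$ is nonincreasing by Lemma \ref{lem-AC}. So each flow exists and satisfies \eqref{eq-B} until $\cV=\cV_0$, and the elapsed time tends to infinity with $i$.

Translate time so that the flows end simultaneously, and pull them back by the diffeomorphisms $\Psi$ at the final time. The final metrics are then bounded in $C^\infty$ and uniformly equivalent to a fixed model. By the curvature bounds, a subsequence of the flows converges to an ancient solution on $S^3$. The limit has the Killing field $X_{a,b}$, satisfies \eqref{eq-B}, and has $|X_{a,b}|\to1$ as $t\to-\infty$. Its volume is comparable to $|t|$, so it is of Type I and collapsed. Its pair is $\{a,b\}$, because the last two integrals in \eqref{eq-inv} pass to the limit.

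The approximating flows are $T^2$-invariant, and $U(2)$-invariant if $a=b$. By Ebin's slice theorem \cite{Eb}, their isometry groups embed in that of the final limit metric. By \cite{Ko}, its isometries preserve the whole flow. In particular $g_1$ is a family of Berger metrics.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The noncollapsed solutions satisfy (b) by \cite[Section 11]{Pe}. At the start of the previous proof we saw that $g_\lambda$ satisfies (b) and that (b) implies (a).

Assume (a). By Propositions \ref{prop-II} and \ref{prop-I}, the solution is either noncollapsed or a Type I solution on $S^3$. In the first case (c) follows from \cite{Br2,BDS}, and in the second from Theorem \ref{thm-I}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-high}]
By Propositions \ref{prop-II} and \ref{prop-I} the solution is noncollapsed. If $M$ is noncompact, it is the cylinder or the Bryant soliton by \cite{BN}. If $M$ is compact, it is homeomorphic to a sphere by \cite{MM}. Being weakly PIC2, it is then diffeomorphic to $S^n$ by the classification in \cite{BS}. By \cite{BDNS}, the solution is round or is Perelman's solution.
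\end{proof}

\appendix
\section{A priori estimates}

\subsection{Volume and curvature}
The first two lemmas are Perelman's arguments \cite[Sections 7 and 11]{Pe}. We include them to show that they need no prior noncollapsing.

\begin{lemma}\label{lem-volume}
If an admissible solution satisfies $\vol B_t(x,r)\ge wr^n$, then $R\le C(n,w,A)r^{-2}$ on $B_t(x,Ar)\times(-\infty,t]$.
\end{lemma}

\begin{proof}
Otherwise, point picking at time $t$ gives points $y_i\in B_t(x_i,(A+1)r_i)$ with $R(y_i)r_i^2\to\infty$, such that $R\le4R(y_i)$ on balls about $y_i$ whose rescaled radii tend to infinity. This bound holds at earlier times because $\pd_tR\ge0$. By Bishop--Gromov, the rescaled flows subconverge to a nonflat ancient solution with bounded curvature and Euclidean volume growth. No such weakly PIC2 solution exists, by \cite[11.4]{Pe} and \cite[Lemma 4.2]{BCW}.
\end{proof}

\begin{lemma}\label{lem-criterion}
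Suppose that an admissible solution has times $t_i\to-\infty$ at which it is $\kappa$-noncollapsed on scales $r\le\sqrt{|t_i|}$, with $\kappa$ independent of $i$. Then it is noncollapsed.
\end{lemma}

\begin{proof}
Let $\ell$ be the reduced distance from an arbitrary point $(x,t)$, and put $\tau=t-t_i$. At time $t_i$ there is a point $q$ with $\ell\le n/2$. The Harnack inequality gives $|\nabla\ell|^2+R\le C\ell/\tau$ \cite[7.2]{Pe}. Hence $\ell\le C$ and $R\le C/\tau$ on $B_{t_i}(q,\sqrt\tau)$. For large $i$, the hypothesis then bounds the reduced volume at time $t_i$ below by $c(n)\kappa$. By monotonicity, the same bound holds for all $\tau$. Now \cite[7.3]{Pe} and $\pd_tR\ge0$ give noncollapsing at $(x,t)$ with a uniform constant.
\end{proof}

\begin{lemma}\label{lem-product}
If a time slice of an admissible solution is $N\times\R$, with $N$ compact and simply connected, then the solution is the round cylinder.
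\end{lemma}

\begin{proof}
By the strong maximum principle the flow splits at all earlier times. If $n=3$, the factor $N$ is round or is the King--Rosenau solution \cite{DHS}, and the latter produces a cigar limit.

Let $n\ge4$, and tilt $e_4$ toward the line in the uniform PIC inequality. If $n=4$, this gives $\Ric\ge cRg$ on $N$. If $n\ge5$, it gives
\[
R_{1313}+\sigma^2R_{1414}+R_{2323}+\sigma^2R_{2424}-2\sigma R_{1234}\ge cR\qquad(0\le\sigma\le1)
\]
on $N$. A compact ancient solution with either property has constant curvature \cite{BHS}.
\end{proof}

\subsection{Linear equations on collapsed manifolds}\label{sec-linear}
Consider a Ricci flow, or a fixed metric, on a closed manifold. Assume that $\Rm=\cO(\tau^{-1})$ and $\diam\le C\sqrt\tau$ on a time interval $[t_0,t_1]$ of length comparable to $\tau$. Balls of radius $c\sqrt\tau$ have bounded geometry after being pulled back by the exponential map. So interior parabolic and elliptic estimates hold at scale $\sqrt\tau$, whatever the injectivity radius.

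Let $u\ge0$ solve $(\pd_t-\Delta)u=\langle Y,\nabla u\rangle+Wu$, where $Y=\cO(\tau^{-1/2})$ and $W=\cO(\tau^{-1})$. The mean values of $u$ at different times are comparable. The local Harnack inequality, applied along a chain of boundedly many balls, therefore gives
\begin{equation}\label{eq-mean}
C^{-1}\avg u(\cdot,t_0)\le u(\cdot,t_1)\le C\avg u(\cdot,t_0).
\end{equation}
If $W=0$, we may apply this to $u-\min u(\cdot,t_0)$ and obtain, for solutions of any sign,
\begin{equation}\label{eq-osc}
\osc u(\cdot,t_1)\le(1-c)\osc u(\cdot,t_0).
\end{equation}
For a fixed metric, \eqref{eq-osc} shows that heat solutions of mean zero decay like $e^{-ct/\tau}$. Integrating in time and using elliptic estimates, we find that
\begin{equation}\label{eq-poisson}
\Delta w=\cO(\tau^{-p})\quad\Longrightarrow\quad w-\avg w=\cO(\tau^{1-p}).
\end{equation}

\begin{lemma}\label{lem-AC}
On a closed 3-dimensional Ricci flow with $R>0$, let $h$ be a symmetric 2-tensor or a 2-form solving $\pd_th=\Delta_Lh+Q$. Then, in the barrier sense,
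\[
(\pd_t-\Delta)|h|\le\frac{2|\Ric|^2}R|h|+|Q| .
\]
Consequently $\frac d{dt}\max(|h|/R)\le\max(|Q|/R)$.
\end{lemma}

\begin{proof}
We have $(\pd_t-\Delta)|h|\le2\Rm(h,h)/|h|+|Q|$. So it suffices to know that $R\cdot\Rm(h,h)\le|\Ric|^2|h|^2$. For symmetric tensors this is the inequality of Anderson and Chow \cite{AC}.

For 2-forms, $\Delta_L$ is the Hodge Laplacian and $\Rm(h,h)\le K_1|h|^2$, where $K_1\ge K_2\ge K_3$ are the principal sectional curvatures. It remains to observe that
\[
|\Ric|^2-K_1R=2(K_2^2+K_2K_3+K_3^2)\ge0 .
\]
The last assertion follows from $(\pd_t-\Delta)R=2|\Ric|^2$.
\end{proof}

\end{document}
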